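\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Quantization for almost all self-affine measures]{On the quantization and the
multifractal formalism for almost all self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix invertible $d\times d$ matrices of norm less than $1/2$ and a probability vector.
We prove that, for almost all translations, the associated self-affine measure has a
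quantization dimension of every positive order and an $L^q$-spectrum for every $0<q<1$.
Under a quasi-multiplicativity condition, which almost every tuple of matrices
satisfies, we compute both, and we establish the multifractal formalism on the whole
corresponding range. In general the answer is not Falconer's singular value formula; it
results from at most $d$ successive tangent constructions. For such matrices this
settles the range $0\le q\le1$ of problems raised by Falconer and by Barral and Feng. We
also prove the formula for individual strongly irreducible and proximal systems for
which the Lyapunov dimension formula is available.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Quantization theory asks how well a probability measure can be approximated by measures
with at most $n$ atoms. The question comes from signal compression, and the standard
mathematical reference is \cite{GL}. For a compactly supported probability measure $\mu$
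on $\R^d$ and $r>0$, the $n$\emph{th quantization error} of order $r$ is
\[
e_{n,r}(\mu):=\inf\Big\{\Big(\int \operatorname{dist}(z,\Gamma)^r\,d\mu(z)\Big)^{1/r}:
\Gamma\subset\R^d,\ 1\le\card\Gamma\le n\Big\}.
\]
The \emph{quantization dimension} $D_r(\mu)$ is the limit of
$\log n/(-\log e_{n,r}(\mu))$, if it exists. Two related objects are the
$L^q$\emph{-spectrum}
\[
\beta(\mu,q):=\lim_{\rho\to0}\frac{\log S_q(\mu,\rho)}{-\log\rho},\qquad
S_q(\mu,\rho):=\sum_Q\mu(Q)^q,
\]
where $Q$ runs over the half-open grid cubes of side $\rho$ and positive measure, and the
Hausdorff dimension of the level sets
\[
E(\mu,\alpha):=\Big\{z:\lim_{\rho\to0}\frac{\log\mu(B(z,\rho))}{\log\rho}=\alpha\Big\}.
\]
Quantization of positive order is governed by the range $0<q<1$ of the $L^q$-spectrum
\cite{KNZ}. For separated conformal systems a single function, the temperature function,
determines all three objects \cite{GL,LM}. Kesseb\"ohmer and Zhu \cite{KZ} proved that
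$D_r$ exists for self-affine measures on Bedford--McMullen carpets and computed it. They
found that it is in general not the value predicted by the dimensions of the level sets.
We study the same three questions (existence, value, and relation to the level sets) for
general self-affine measures, in any dimension and with overlaps allowed.

Let $N\ge2$, let $A_1,\dots,A_N$ be invertible real $d\times d$ matrices of norm less
than one, and let $(p_1,\dots,p_N)$ be a probability vector with positive entries. For
$a=(a_1,\dots,a_N)\in\R^{dN}$ put $f_i(z):=A_iz+a_i$. The \emph{self-affine measure}
$\mu^a$ is the probability measure with $\mu^a=\sum_ip_i\,f_i\mu^a$; we write $f\mu$ for
the image of $\mu$ under $f$. Let $\Sigma$ be the space of sequences $x=x_0x_1\cdots$
over $\{1,\dots,N\}$ and put $x|n:=x_0\cdots x_{n-1}$. For a finite word $u$ we denote its
length by $|u|$, its cylinder by $[u]$, and the products along $u$ by $A_u,f_u,p_u$. Then
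$\mu^a=\pi^a\PP$, where $\PP[u]:=p_u$ and $\pi^ax:=\sum_{n\ge0}A_{x|n}a_{x_n}$. Let
$\alpha_1(u)\ge\dots\ge\alpha_d(u)$ be the singular values of $A_u$, and put
$\phi_k(u):=\alpha_1(u)\cdots\alpha_k(u)=\|\Lambda^kA_u\|$. The matrices are called
\emph{quasi-multiplicative} if there are $\kappa>0$ and a finite set $F$ of words such
that, for any words $u,v$, some $c\in F$ satisfies
\begin{equation}\label{QM}
\phi_k(ucv)\ge\kappa\,\phi_k(u)\phi_k(v)\quad\text{for all }1\le k\le d.\tag{QM}
\end{equation}
This is trivially true for similarities and for diagonal matrices with decreasing
positive diagonals. It also holds if the matrices act on every $\Lambda^k\R^d$,
$1\le k<d$, \emph{strongly irreducibly} (no finite union of proper non-zero subspaces is
invariant) and \emph{proximally} (some product has a simple dominant eigenvalue); see
Section \ref{sec:ind}. The latter is the case for Lebesgue almost every tuple of
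matrices (cf.\ \cite{BV}).

For a shift-invariant probability measure $\nu$ on $\Sigma$, let $h(\nu)$ be its entropy
and put
\[
H(\nu):=-\sum_i\nu[i]\log p_i,\qquad
\chi_i(\nu):=-\lim_{n\to\infty}\frac1n\int\log\alpha_i(x|n)\,d\nu(x).
\]
We define numbers $\gamma_1,\gamma_2,\dots$ and $1=q_0\ge q_1\ge\cdots$ recursively,
starting with $k=0$. Given $\gamma_1,\dots,\gamma_k$ and $q_k$, put
\begin{equation}\label{tk}
t_k(q):=\sup_\nu\frac{h(\nu)-qH(\nu)-\sum_{i\le k}(1-q\gamma_i)\chi_i(\nu)}
{\chi_{k+1}(\nu)}\quad\text{if }k<d,\qquad t_d:=0.
\end{equation}
This function is convex and Lipschitz. If $t_k(0)\le1$ we stop, and set $k_*:=k$ and
$q_j:=0$ for $j>k$. Otherwise we set
\begin{equation}\label{gamma}
\gamma_{k+1}:=\max_{0<q\le q_k}\frac{1-t_k(q)}{q}
\end{equation}
and let $q_{k+1}$ be the smallest maximizer. Thus $1-q\gamma_{k+1}$ is the line through
$(0,1)$ which supports the graph of $t_k|_{[0,q_k]}$ from below. Finally, define
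\begin{equation}\label{T}
T(q):=\sum_{i\le k}(1-q\gamma_i)+t_k(q)\qquad\text{for }q_{k+1}\le q\le q_k,\quad
0\le k\le k_*.
\end{equation}
By Lemma \ref{lem:T} and \eqref{gibbs} below, if \eqref{QM} holds, then for $k<d$ and
$q$ in this interval $t_k(q)$ is also the solution $t$ of the pressure equation
\[
\lim_{n\to\infty}\frac1n\log\sum_{|u|=n}p_u^q\,\alpha_1(u)^{1-q\gamma_1}\cdots
\alpha_k(u)^{1-q\gamma_k}\,\alpha_{k+1}(u)^t=0 .
\]
The main result is as follows.

\begin{theorem}\label{thm1}
Assume \eqref{QM} and $\max_i\|A_i\|<1/2$. Then $T$ is convex and continuously
differentiable on $[0,1]$, and the following hold for Lebesgue almost every
$a\in\R^{dN}$.
\begin{enumerate}[(a)]
\item For every $q\in[0,1]$, the limit $\beta(\mu^a,q)$ exists and equals $T(q)$.
\item For every $r>0$, the quantization dimension exists and
\[
D_r(\mu^a)=\frac{r\vartheta_r}{1-\vartheta_r},\quad\text{where $\vartheta_r\in(0,1)$ is
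the solution of }T(\vartheta_r)=r\vartheta_r .
\]
\item For every $\alpha\in[-T'(1),-T'(0)]$,
\[
\dim_HE(\mu^a,\alpha)=\min_{0\le q\le1}\big(q\alpha+T(q)\big).
\]
\end{enumerate}
\end{theorem}

By (b) and (c), the discrepancy found in \cite{KZ} is exceptional: for almost all
translations the quantization dimension is given by the multifractal temperature
function, as it is for conformal systems.

Existence does not require \eqref{QM}. For $0<\rho\le1$ and $0<q<1$ put
\begin{gather*}
K_\rho(u):=\prod_{i=1}^d\max\{1,\alpha_i(u)/\rho\}=\max_{0\le k\le d}\rho^{-k}\phi_k(u),\\
W_q(\rho):=\sup\big\{\eta(\Sigma)\,t^{q-1}:\ t>0,\ 0\le\eta\le\PP,\
\eta[u]\le tK_\rho(u)\text{ for all words }u\big\},
\end{gather*}
where $\eta$ runs over Borel measures on $\Sigma$.

\begin{theorem}\label{thm2}
Let $A_1,\dots,A_N$ be any invertible matrices with $\max_i\|A_i\|<1/2$. Then
$T_*(q):=\lim_{\rho\to0}\log W_q(\rho)/(-\log\rho)$ exists for $0<q<1$. For almost every
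$a$ we have $\beta(\mu^a,q)=T_*(q)$ for all $0<q<1$, and Theorem \ref{thm1}(b) holds with
$T_*$ in place of $T$.
\end{theorem}

The third result concerns individual translations and needs only $\|A_i\|<1$.

\begin{theorem}\label{thm3}
Let the matrices act strongly irreducibly and proximally on $\Lambda^k\R^d$ for
$1\le k<d$, and fix $a$. Suppose that, for every $n$, each self-affine measure with
positive weights for $(f_u)_{|u|=n}$ has dimension equal to the minimum of $d$ and its
Lyapunov dimension. Then (a) and (b) of Theorem \ref{thm1} hold for this $a$.
\end{theorem}

Under the stated assumptions on the matrices, the dimension hypothesis is known to hold
in the following two cases, both of which pass to iterates: if $d=2$ and the maps are
exponentially separated and have no common fixed point \cite{HR}, and if $d=3$ and the
strong open set condition holds \cite{Ra}. For recent work on the hypothesis in arbitrary
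dimension see \cite{LPZ}.

\begin{remark}
Falconer \cite{Fa99} determined the almost sure $L^q$-spectrum for $1<q\le2$ in terms of
his singular value function. He asked what happens for other $q$, and what the
multifractal structure of $\mu^a$ is. For $0<q<1$, Barral and Feng
\cite[Theorem 1.3(i)]{BF13} verified his formula and the multifractal formalism when the
predicted $L^q$-dimension is below $1$ and the predicted dimension of the level set is at
most $1$. Only the largest singular value matters there, and under \eqref{QM} this is the
piece $k=0$ of \eqref{T}. They also showed that Falconer's formula cannot hold on all of
$(0,1)$, treated a non-overlapping planar example, and asked for the right formula
\cite[Remark 1.5]{BF13}. Example \ref{ex} gives it in closed form for the matrices they
considered.
\end{remark}

\begin{remark}
For $d=1$ the tangent construction is due to Barral and Feng \cite{BF21}, who treated
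exponentially separated self-similar measures on the line. Pressure equations in which
the exponents of the leading singular values are spectra of projections are known for
separated diagonal and box-like systems \cite{FW,Fr,Ko}. Results on the level sets for
dominated planar systems are in \cite{BKK}. For special translations in $\R^3$ even the
box dimension, which is $\beta(\mu^a,0)$, may fail to exist \cite{Box}.
\end{remark}

\begin{remark}
The numbers $\gamma_i$ have a geometric meaning. The set $\pi^a[u]$ meets at most about
$K_\rho(u)$ cubes of side $\rho$. One can spread mass over essentially that many cubes at
the rate of $p_u\prod_{\alpha_i(u)>\rho}(\rho/\alpha_i(u))^{\gamma_i}$ per cube, by
following a different equilibrium state for each direction (Lemma \ref{lem:fill}). The
measures so obtained depend on the scale and are not stationary. To prove (c) we have to
show that, at all small scales, they put this mass next to the typical points of one
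ergodic measure. This is done by a cancellation estimate (Lemma \ref{lem:cancel}).
\end{remark}

\section{Preliminaries}

Throughout, $\rho\in(0,1]$ is a scale, $K:=K_\rho$, and
$j(u):=\card\{i:\alpha_i(u)>\rho\}$. Constants denoted by $C$ may change from line to
line. Since $\pi^a[u]$ lies in an ellipsoid with semi-axes $C\alpha_i(u)$,
\begin{equation}\label{cover}
\text{the $\rho$-neighbourhood of $\pi^a[u]$ meets at most $CK(u)$ grid cubes of side
$\rho$,}
\end{equation}
locally uniformly in $a$. Appending a letter to $u$ changes $K(u)$ by a bounded factor.
Changing $\rho$ by a bounded factor changes $S_q(\mu,\rho)$ by a bounded factor.

\subsection{On the $L_r$-quantization}

The following lemma is essentially contained in \cite{KNZ}. We include the short proof.

\begin{lemma}\label{lem:quant}
Suppose that $\beta(q):=\beta(\mu,q)$ exists and is positive for $0<q<1$. Then for $r>0$
the equation $\beta(\vartheta)=r\vartheta$ has a unique solution in $(0,1)$, and
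$D_r(\mu)=r\vartheta/(1-\vartheta)$.
\end{lemma}

\begin{proof}
The first claim holds because $\beta$ is convex, non-increasing and at most $d(1-q)$.
Let $\vartheta<q<1$. The sum of $(\mu(Q)\operatorname{diam}(Q)^r)^q$ over all dyadic
cubes of side at most $1$ is finite. Starting from the unit cubes which meet the support,
subdivide a cube as long as $\mu(Q)\operatorname{diam}(Q)^r\ge t$. For $0<t<1$ this ends
with at most $Ct^{-q}$ cubes, and their centres form a set $\Gamma$ with
$\int\operatorname{dist}(z,\Gamma)^rd\mu\le Ct^{1-q}$. So the upper limit defining $D_r$
is at most $rq/(1-q)$.

Now let $q<\vartheta$ be a point of differentiability of $\beta$. Put $\alpha:=-\beta'(q)$
and $f:=q\alpha+\beta(q)>q(\alpha+r)$, and let $\epsilon>0$ be small. The cubes of mass
outside $[\rho^{\alpha+\epsilon},\rho^{\alpha-\epsilon}]$ contribute at most
$\rho^{\delta\epsilon}(\rho^{\delta\alpha}S_{q-\delta}+\rho^{-\delta\alpha}S_{q+\delta})$
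to $S_q$, which is $o(S_q)$ for small fixed $\delta>0$. Hence, for all small $\rho$, at
least $\rho^{-f+2\epsilon}$ cubes have mass at least $\rho^{\alpha+\epsilon}$. Given $n$,
choose $\rho$ with $\rho^{-f+2\epsilon}=2\cdot5^dn$. Any $n$ points have distance at least
$\rho$ from half of these cubes, so $e_{n,r}^r\ge\frac12\rho^{\alpha+r-f+3\epsilon}$. As
$\alpha+r-f<f(1-q)/q$, the lower limit is at least $rq/(1-q)$. Let $q\to\vartheta$ in both
bounds.
\end{proof}

\subsection{On the temperature function}

In this subsection we assume \eqref{QM}. For $q\in[0,1]$ and $s\in\R^d$ let
\[
P(q,s):=\sup_\nu\Big(h(\nu)-qH(\nu)-\sum_is_i\chi_i(\nu)\Big),\qquad
\mathcal C:=\{s:s_1\ge\dots\ge s_d\ge0\}.
\]
For $s\in\mathcal C$, with $s_{d+1}:=0$, the function
$\Phi(u):=p_u^q\prod_i\alpha_i(u)^{s_i}=p_u^q\prod_i\phi_i(u)^{s_i-s_{i+1}}$ is
submultiplicative, and $\max_{c\in F}\Phi(ucv)\ge C^{-1}\Phi(u)\Phi(v)$. By the
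subadditive variational principle \cite{CFH} and \cite[Theorem 5.5]{Fe11}, the supremum is
then attained at a unique $\nu$, the \emph{equilibrium state}. It is ergodic and
\begin{equation}\label{gibbs}
C^{-1}\nu[u]\le e^{-|u|P(q,s)}\Phi(u)\le C\nu[u]\quad\text{for all words }u.
\end{equation}

\begin{lemma}\label{lem:diff}
The restriction of $P$ to $[0,1]\times\mathcal C$ is differentiable at every point,
boundary points included. Its gradient is $-(H,\chi_1,\dots,\chi_d)(\nu)$, where $\nu$ is
the equilibrium state.
\end{lemma}

\begin{proof}
For $z=(q,s)$ write the expression being maximized as $h(\nu)+L_\nu(z)$, where
$L_\nu(z)=-qH(\nu)+\sum_iw_i\lambda_i(\nu)$, $w_i:=s_i-s_{i+1}\ge0$ and
$\lambda_i:=-\chi_1-\dots-\chi_i$. The functions $h,\lambda_i$ are bounded and upper
semicontinuous, and $H,P$ are continuous. Let $z_n\to z$, with equilibrium states $\nu_n$
and $\nu$. Every limit point of $(\nu_n)$ is an equilibrium state for $z$, so
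$\nu_n\to\nu$. Since $P(z_n)\to P(z)$, we also get $\lambda_i(\nu_n)\to\lambda_i(\nu)$
whenever $w_i>0$. If $w_i=0$, then the increment of $w_i$ is non-negative and
$\limsup\lambda_i(\nu_n)\le\lambda_i(\nu)$. Therefore
\[
L_\nu(z_n-z)\le P(z_n)-P(z)\le L_{\nu_n}(z_n-z)\le L_\nu(z_n-z)+o(|z_n-z|).\qedhere
\]
\end{proof}

With the convention $1/\chi_{d+1}:=0$, we introduce the following functions of $\nu$:
\begin{gather*}
h_k:=h-\sum_{i\le k}\chi_i\quad(0\le k\le d),\qquad
D:=\min_{t\ge0}\Big(ht+\sum_{i=1}^d(1-t\chi_i)^+\Big),\\
H_k:=H-\sum_{i\le k}\gamma_i\chi_i,\qquad
\Delta_k:=\sum_{i\le k}\gamma_i+\frac{H_k}{\chi_{k+1}}\quad(0\le k\le k_*).
\end{gather*}
If $0\le h_k\le\chi_{k+1}$, then $D=k+h_k/\chi_{k+1}$. Thus $D$ is the minimum of $d$ and
the Lyapunov dimension. Note that
\begin{equation}\label{Delta}
\Delta_{k-1}-\Delta_k=H_k\,(1/\chi_k-1/\chi_{k+1}).
\end{equation}
For $q_{k+1}\le q\le q_k$ and $k\le k_*$ put
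$s(q):=(1-q\gamma_1,\dots,1-q\gamma_k,t_k(q),0,\dots,0)\in\R^d$, where the entry $t_d$ is
omitted if $k=d$. Then $T(q)=\sum_is_i(q)$.

\begin{lemma}\label{lem:T}
The function $s(q)$ is well defined and continuous, it takes values in $\mathcal C$, and
$T>0$ on $[0,1)$. Let $\nu_q$ be the equilibrium state for $(q,s(q))$.
\begin{enumerate}[(A)]
\item If $1\le k\le d$ and $q\ge q_k$, then $P(q,s(q))=0$ and $s_i(q)=0$ for $i>k$.
\item If $1\le k\le k_*$, then $h_k(\nu_{q_k})=H_k(\nu_{q_k})\ge0$.
\item $T$ is convex and $C^1$. For every $q\in[0,1]$ we have $D(\nu_q)=T(q)-qT'(q)$, and
there is $k\le k_*$ with $h_k(\nu_q)>0$ and $\Delta_k(\nu_q)=-T'(q)$.
\item If $0<q<1$ and $1\le k\le d$, then the measure $\nu_{\max\{q,q_k\}}$ satisfies
\[
h-qH-\sum_{i\le k}s_i(q)\chi_i=(1-q)h_k^+ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Pi_k(q):=\sup_\nu(h_k-qH_k)$. The exponents $\chi_i$ lie between two positive
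constants. So $\Pi_k(q)$ has the sign of $t_k(q)$ if $k<d$, and the sign of
$t_{k-1}(q)-(1-q\gamma_k)$ if $k\ge1$. Also $\Pi_0(q)=\log\sum_ip_i^q$. The choice of
$q_k$ now gives
\begin{equation}\label{Pi}
\Pi_k(q_k)=0,\qquad\Pi_k>0\text{ on }[0,q_k)\qquad(0\le k\le k_*).
\end{equation}
In particular $t_k(q_k)=0$, so $s(q)$ is well defined and continuous, and (A) holds. For
$k<k_*$ we get $\gamma_{k+1}\ge1/q_k$ and $1-q_{k+1}\gamma_{k+1}=t_k(q_{k+1})\ge0$, that
is,
\[
1\le\gamma_1\le1/q_1\le\gamma_2\le1/q_2\le\cdots .
\]
For $k\ge1$ the inequality $t_k(q)\le1-q\gamma_k$ holds at both ends of $[q_{k+1},q_k]$,
hence on the whole interval by convexity. Thus $s(q)\in\mathcal C$, and
$T(q)\ge s_1(q)>0$ for $q<1$.

Suppose $q_{k+1}<q_k$. On $[q_{k+1},q_k]$, with one-sided derivatives at the ends,
\begin{equation}\label{deriv}
t_k'(q)=-\frac{H_k(\nu_q)}{\chi_{k+1}(\nu_q)},\qquad-T'(q)=\Delta_k(\nu_q),\qquad
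T(q)-qT'(q)=k+\frac{h_k(\nu_q)}{\chi_{k+1}(\nu_q)}.
\end{equation}
This is trivial for $k=d$. For $k<d$ it follows by differentiating $P(q,s(q))=0$ with
Lemma \ref{lem:diff}.

\emph{ad (B):} All functions are evaluated at $\nu_{q_k}$. By \eqref{Pi} we have
$h_k=q_kH_k$. For $q\le q_k$ the vector $(1-q\gamma_1,\dots,1-q\gamma_k,0,\dots,0)$ lies in
$\mathcal C$. So the left derivative of $\Pi_k$ at $q_k$ is $-H_k$, and \eqref{Pi} gives
$H_k\ge0$. This proves (B) if $q_k=1$. We show by induction on $k\le k_*$ that
\begin{equation}\label{crit}
q_k<1\quad\Longrightarrow\quad q_k<q_{k-1}\text{ and }h_k=H_k=0 .
\end{equation}
If $q_k=q_{k-1}<1$, the induction hypothesis would give $H_{k-1}=0$, hence $H_k<0$. So
$q_k<q_{k-1}$. By \eqref{gamma} the right derivative of $t_{k-1}$ at $q_k$ is at least
$-\gamma_k$. By \eqref{deriv} this means $H_k\le0$, and \eqref{crit} follows.

\emph{ad (C):} By \eqref{Delta}, \eqref{deriv} and \eqref{crit}, the one-sided derivatives
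of $T$ agree at each $q_k\in(0,1)$. Being piecewise convex and differentiable, $T$ is
convex and $C^1$. Let $q_{k+1}<q_k$. The function $T-qT'$ is non-increasing, and its value
at $q_{k+1}$ is at most $k+1$, by \eqref{crit} or by the stopping rule. Hence
\begin{equation}\label{unsat}
h_k(\nu_q)\le\chi_{k+1}(\nu_q)\quad\text{for }q_{k+1}\le q\le q_k .
\end{equation}
If $q_{k+1}\le q<q_k$, then at $\nu_q$ the number $h_k-qH_k$ equals $t_k(q)\chi_{k+1}$ for
$k<d$, and $\Pi_d(q)$ for $k=d$. So it is positive, whereas $h_k-q_kH_k\le0$. It follows
that $H_k>0$ and $h_k>0$, which proves (C) for $q<1$. For $q=1$ take the largest $k$ with
$q_k=1$. Then $\nu_1=\PP$ and $h_k(\PP)\ge0$, so the formula for $D$ holds. If
$h_k(\PP)=0$, then $k\ge1$, and $k-1$ has the required properties by (B) and \eqref{Delta}.

\emph{ad (D):} If $q<q_k$, the left side is $h_k-qH_k$, and we use (B). If $q\ge q_k$, the
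left side vanishes by (A). In this case $q\in[q_{j+1},q_j)$ for some $j<k$, so
$h_k\le h_{j+1}\le0$ by \eqref{unsat}.
\end{proof}

\subsection{On transversality}

In this subsection $\lambda:=\max_i\|A_i\|<1/2$. Fix a non-negative
$\psi\in C_c^\infty(\R^{dN})$ which equals $1$ on an arbitrarily large ball, and write
$\EE X:=\int X(a)\psi(a)\,da$. It suffices to prove almost sure statements for $a$ in this
ball. We use the transversality of Falconer and Solomyak \cite{Fa88,So} in the Fourier
form of \cite{FF}: if $x\ne y$ have longest common prefix $w$, then
\begin{equation}\label{trans}
\big|\EE\,e^{i\xi\cdot(\pi^ax-\pi^ay)}\big|\le C(1+|A_w^{\top}\xi|)^{-2d-1}.
\end{equation}
Indeed, $\pi^ax-\pi^ay=A_wMa$ with $M$ linear. Let $j\ne j'$ be the letters following $w$
in $x$ and $y$. For $a_j=\zeta$, $a_{j'}=-\zeta$ and all other $a_i=0$ we have
$|Ma-2\zeta|\le2|\zeta|\lambda/(1-\lambda)$. So $|M^\top\zeta|\ge C^{-1}|\zeta|$, and
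\eqref{trans} follows from the decay of $\widehat\psi$.

Fix a smooth probability density $\omega$ supported in the unit ball of $\R^d$. For a
finite signed measure $\eta$ on $\Sigma$, let $\eta^a_\rho$ be the convolution of
$\pi^a\eta$ with $\rho^{-d}\omega(\cdot/\rho)$. Let $L\ge\log_2(1/\rho)$ be a positive
integer, so that $K(w)=1$ if $|w|=L$. By \eqref{trans},
\begin{equation}\label{second}
\EE\big|\widehat{\pi^a\eta}(\xi)\big|^2\le
C\sum_{|w|<L}\frac{|\eta|[w]^2}{(1+|A_w^\top\xi|)^{2d+1}}+C\sum_{|w|=L}|\eta|[w]^2 .
\end{equation}
In singular coordinates for $A_w$ we find
\begin{equation}\label{integral}
\int\frac{|\widehat\omega(\rho\xi)|^2\,d\xi}{(1+|A_w^\top\xi|)^{2d}}\le
C\prod_{i=1}^d\int_\R\frac{dt}{(1+\rho|t|)^2(1+\alpha_i(w)|t|)^2}\le\frac{C}{\rho^dK(w)}.
\end{equation}
If $\eta\ge0$, then $\pi^a\eta(Q)\le\int_{3Q}\eta^a_\rho$ for each cube $Q$ of side $\rho$.
The Cauchy--Schwarz inequality and Plancherel's theorem therefore give
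\begin{equation}\label{energy}
\EE\,S_2(\pi^a\eta,\rho)\le C\rho^d\,\EE\|\eta^a_\rho\|_2^2\le
C\sum_{|w|\le L}\frac{\eta[w]^2}{K(w)}.
\end{equation}
The next lemma shows that two measures which agree on the cylinders of some length, and
have entropy to spare up to that length, have nearly equal projections down to scale
$\rho$.

\begin{lemma}\label{lem:cancel}
There is $\theta>0$, depending only on the matrices, with the following property. Let
$|u|+\ell\le L$, $0<b\le1$ and $B>0$. Let $\eta$ be a signed measure on $[u]$ such that
$\eta[uv]=0$ whenever $|v|=\ell$, and
\[
|\eta|[uv]\le B\,e^{-b\min\{|v|,\ell\}}\,\frac{K(uv)}{K(u)}\quad\text{whenever }|uv|\le L.
\]
Then $\EE\|\eta^a_\rho\|_1\le CLB\,e^{-\theta b\ell/2}$.
\end{lemma}

\begin{proof}
Put $R:=2^{\ell/(2d+2)}$. Choose $\theta\in(0,\log2)$, independently of $\ell$, so small
that $R\,\alpha_d(v)\ge e^{\theta\ell}$ whenever $|v|<\theta\ell$. By \eqref{cover},
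Cauchy--Schwarz and Plancherel,
\[
\EE\|\eta^a_\rho\|_1^2\le C\rho^dK(u)\int\EE\big|\widehat{\pi^a\eta}(\xi)\big|^2\,
|\widehat\omega(\rho\xi)|^2\,d\xi .
\]
If $|A_u^\top\xi|\le R$, then $\xi\cdot\pi^ax$ varies by at most $CR2^{-\ell}$ on each
$[uv]$ with $|v|=\ell$. Hence $|\widehat{\pi^a\eta}(\xi)|\le CBR2^{-\ell}$. By
\eqref{integral} with $w=u$, these $\xi$ contribute at most
$CB^2R^{2d+2}4^{-\ell}=CB^22^{-\ell}$.

If $|A_u^\top\xi|>R$ and $|v|<\theta\ell$, then $|A_{uv}^\top\xi|\ge e^{\theta\ell}$. By
\eqref{second} and \eqref{integral}, the remaining $\xi$ contribute at most
\[
C\Big(e^{-\theta\ell}\sum_{|v|<\theta\ell}+\sum_{\theta\ell\le|v|\le L-|u|}\Big)
|\eta|[uv]^2\,\frac{K(u)}{K(uv)}\le CLB^2(e^{-\theta\ell}+e^{-\theta b\ell}),
\]
because the masses $|\eta|[uv]$ on each level add up to at most $B$. Another application
of Cauchy--Schwarz finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

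We assume \eqref{QM} throughout this section. The first three lemmas do not use the
bound $1/2$ on the norms. Put
\[
\Psi_q(u):=\prod_{i\le j(u)}(\alpha_i(u)/\rho)^{s_i(q)}.
\]

\begin{lemma}\label{lem:upper}
For every $a$ and $q\in[0,1]$ there is $C$ such that $S_q(f_u\mu^a,\rho)\le C\Psi_q(u)$ for
all $u$ and $\rho$. In particular, $S_q(\mu^a,\rho)\le C\rho^{-T(q)}$.
\end{lemma}

\begin{proof}
We use induction on $k=j(u)$. The case $k=0$ follows from \eqref{cover}. Let $k\ge1$, and
suppose first that $q\ge q_k$. Let $\Gamma$ be the set of minimal words $v$ with
$\alpha_k(uv)\le\rho$; their cylinders partition $\Sigma$. For $v\in\Gamma$ we have
$j(uv)<k$ and $\alpha_k(uv)\ge C^{-1}\rho$. By submultiplicativity and
Lemma \ref{lem:T}(A),
\[
\Psi_q(uv)\le C\prod_{i\le k}(\alpha_i(uv)/\rho)^{s_i(q)}\le
C\Psi_q(u)\prod_{i=1}^d\alpha_i(v)^{s_i(q)}.
\]
The subadditivity of $t\mapsto t^q$, the induction hypothesis and \eqref{gibbs} give
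\[
S_q(f_u\mu^a,\rho)\le\sum_{v\in\Gamma}p_v^qS_q(f_{uv}\mu^a,\rho)\le
C\Psi_q(u)\sum_{v\in\Gamma}\nu_q[v]=C\Psi_q(u).
\]
If $q<q_k$, then H\"older's inequality, \eqref{cover} and the case just treated give
\[
S_q(f_u\mu^a,\rho)\le CK(u)^{1-q/q_k}\,\Psi_{q_k}(u)^{q/q_k}=C\Psi_q(u),
\]
since $(1-q/q_k)+(q/q_k)(1-q_k\gamma_i)=1-q\gamma_i$.
\end{proof}

The lower bounds involve a small parameter $\delta>0$. We write $X\lessapprox Y$ if
$X\le C_\delta\,\rho^{-C\delta}Y$, where $C$ does not depend on $\delta$ and neither
constant depends on $\rho$ or on the words involved. We write $X\approx Y$ if this holds
in both directions. A set of words of equal length is identified with the union of their
cylinders.

\begin{lemma}\label{lem:ext}
Let $\nu$ be ergodic, with characteristics $h,H,\chi_i$, and let $\delta>0$ be small.
There is $\ell_0$ with the following property. Let $j(u)=k\ge1$, put
\[
\ell:=\max\Big\{\ell_0,\Big\lceil\frac{\log(\alpha_k(u)/\rho)}{\chi_k-\delta}\Big\rceil\Big\},
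\]
and let $V_0$ be a set of words of length $\ell$ with $\nu(V_0)\ge1/2$. Then there are
$c\in F$ and $V\subset V_0$ with $\nu(V)\ge1/(4\card F)$ such that, for all $i$ and every
prefix $v'$ of a word $v\in V$, with $n:=|v'|$, the numbers
\[
\log\nu[v']+nh,\quad\log p_{v'}+nH,\quad\log\alpha_i(v')+n\chi_i,\quad
\log\frac{\alpha_i(ucv')}{\alpha_i(u)}+n\chi_i
\]
have modulus at most $\delta\ell$. In particular $\card V\approx e^{h\ell}$, and for
$v\in V$ we have $j(ucv)<k$, and $\alpha_i(ucv)\approx\rho$ if $j(ucv)<i\le k$.
\end{lemma}

\begin{proof}
Apply the theorems of Shannon--McMillan--Breiman, Birkhoff and Kingman, the last one also
to the inverse of the two-sided shift. Outside a set of words $v$ of measure $o(1)$ as
$\ell\to\infty$, the first three numbers are $o(\ell)$ for all prefixes of $v$, and the
third is $o(\ell)$ for all suffixes too. Among the remaining $v\in V_0$, a set of measure
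at least $1/(4\card F)$ satisfies \eqref{QM} with the same $c$. If $v=v'v''$ is in this
set, then
\[
\kappa\,\phi_i(u)\phi_i(v)/\phi_i(v'')\le\phi_i(ucv')\le\phi_i(u)\phi_i(v')\quad
\text{for all }i.
\]
So the fourth number is $o(\ell)$, uniformly in $u$. The last sentence follows from the
choice of $\ell$, which also gives $e^{\delta\ell}\approx1$.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $\delta>0$ be small. For every word $u$ with $j(u)\le k_*$ there is a probability
measure $\eta_u$ on $[u]$ such that
\[
\eta_u[w]\lessapprox\frac{K(w)}{K(u)}\quad\text{for all $w$ extending $u$},\qquad
\frac{d\eta_u}{d\PP}\lessapprox\frac1{p_u}\prod_{i\le j(u)}
\Big(\frac{\alpha_i(u)}\rho\Big)^{\gamma_i-1}.
\]
\end{lemma}

\begin{proof}
We use induction on $k=j(u)$. For $k=0$ take $\eta_u:=\PP(\,\cdot\mid[u])$. For $k\ge1$
apply Lemma \ref{lem:ext} to $\nu:=\nu_{q_k}$, with $V_0$ the set of all words of length
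$\ell$, and put
\[
\eta_u:=\nu(V)^{-1}\sum_{v\in V}\nu[v]\,\eta_{ucv}.
\]
The first estimate is trivial if $w$ is a prefix of $uc$. Let $w=ucv'$, where $v'$ is a
prefix of length $n$ of a word in $V$. Since $h_k(\nu)\ge0$ and $K(u)=\rho^{-k}\phi_k(u)$,
\[
\eta_u[w]\lessapprox e^{-nh}\le e^{-n(\chi_1+\dots+\chi_k)}\approx
\frac{\phi_k(w)}{\phi_k(u)}\le\frac{K(w)}{K(u)}.
\]
For longer $w$, multiply this estimate for $ucv$ by the estimate for $\eta_{ucv}[w]$.
Finally, on $[ucv]$ we have
\[
\frac{d\eta_u}{d\PP}\lessapprox\frac{e^{(H-h)\ell}}{p_u}\prod_{i\le k}
\Big(\frac{\alpha_i(u)e^{-\chi_i\ell}}\rho\Big)^{\gamma_i-1}
=\frac{e^{(H_k-h_k)\ell}}{p_u}\prod_{i\le k}\Big(\frac{\alpha_i(u)}\rho\Big)^{\gamma_i-1},
\]
and $H_k=h_k$ by Lemma \ref{lem:T}(B).
\end{proof}

Part (ii) of the next proposition is the main step. Part (i) is due to Jordan, Pollicott
and Simon \cite{JPS} for a fixed $\nu$, and B\'ar\'any and Mohammadpour \cite{BaMo} gave a
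version for all $\nu$ at once. We include a proof because it uses the same set-up.

\begin{proposition}\label{prop:loc}
Let $\max_i\|A_i\|<1/2$. For almost every $a$, all ergodic measures $\nu$ have the
following properties.
\begin{enumerate}[(i)]
\item $\pi^a\nu$ vanishes on sets of Hausdorff dimension less than $D(\nu)$.
\item If $k\le k_*$ and $h_k(\nu)>0$, then for $\nu$-almost every $x$,
\[
\limsup_{\rho\to0}\frac{\log\mu^a(B(\pi^ax,\rho))}{\log\rho}\le\Delta_k(\nu).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
To treat all $\nu$ together we use a universal measure, as in \cite{Ry}. Let
$\mm:=\sum_{j\ge1}2^{-j}\mm_j$, where the $\mm_j$ enumerate the Markov measures of finite
order with positive rational initial and transition probabilities. For ergodic $\nu$,
\begin{equation}\label{univ}
-\frac1n\log\mm[x|n]\to h(\nu)\quad\text{and}\quad\frac1n\log\frac{\nu[x|n]}{\mm[x|n]}\to0
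\quad\text{for $\nu$-almost every }x.
\end{equation}
Indeed, the upper limit of the first sequence is at most $h(\nu)$ by Birkhoff's theorem.
The rest follows from the Shannon--McMillan--Breiman theorem and the bound
$\nu\{x:\mm[x|n]\ge n^2\nu[x|n]\}\le n^{-2}$.

Call a sequence of sets $B_n$ \emph{negligible} if $B_n$ is a union of cylinders of length
$2n$ and $\mm(B_n)$ decays exponentially. By \eqref{univ} and the Borel--Cantelli lemma,
for every ergodic $\nu$, $\nu$-almost every $x$ then lies in only finitely many $B_n$.

Fix rational numbers $\epsilon,\delta>0$, $h,H\ge0$ and $\log2\le\chi_1\le\dots\le\chi_d$.
We take $h,H,\chi_i$ in a fixed bounded set containing the characteristics of all
invariant measures, and define $h_k,H_k,\Delta_k,D$ from them as before. The constant $C$
hidden in $\lessapprox$, and $c_0,C_1$ below, then depend only on the matrices and the
weights. Put $\rho:=e^{-n}$ and $L:=2n$. Let $Y_n$ be the set of $x$ for which the numbers
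\[
\log\mm[x|m]+mh,\qquad\log p_{x|m}+mH,\qquad\log\alpha_i(x|m)+m\chi_i
\]
have modulus at most $\delta n$ for all $m\le2n$ and all $i$. Let $\zeta$ be the
restriction of $\mm$ to $Y_n$. Call a word $w$ with $|w|\le2n$ \emph{active} if
$\zeta[w]>0$. The number of active words of length $m$ is $\lessapprox e^{hm}$. If the
characteristics of an ergodic $\nu$ are within $\delta/4$ of our rational data, then
$\nu$-almost every $x$ lies in $Y_n$ for all large $n$. There are only countably many
choices of data, so we may discard a null set of $a$ for each of them. Note also that, for
large $n$, cylinders of length $2n$ project to sets of diameter less than $\rho$.

\emph{ad (i):} Active words satisfy
\[
\zeta[w]/K(w)\lessapprox\exp\Big(-h|w|-\sum_i(n-|w|\chi_i)^+\Big)\le\rho^D .
\]
Let $\delta\le c_0\epsilon$ with $c_0$ small. By \eqref{energy} and Borel--Cantelli, for
almost every $a$ we have $S_2(\pi^a\zeta,\rho)\le\rho^{D-\epsilon/2}$ for large $n$. Let
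$B_n$ be the union of the cylinders of length $2n$ which contain some $x\in Y_n$ with
$\pi^a\zeta(B(\pi^ax,2\rho))\ge\rho^{D-\epsilon}$. Then
\[
\mm(B_n)\rho^{D-\epsilon}\le\int\pi^a\zeta(B(z,3\rho))\,d\pi^a\zeta(z)\le
CS_2(\pi^a\zeta,\rho),
\]
so $(B_n)$ is negligible. Let $\nu$ be close to the data as above. Let $X$ be the set of
$x$ such that, for all $n\ge n^*$, $x\in Y_n\setminus B_n$ and
$\nu[x|2n]\le e^{\epsilon n}\mm[x|2n]$. For $x\in X$ and large $n$ we get
$\pi^a(\nu|_X)(B(\pi^ax,\rho))\le\rho^{D-2\epsilon}$. So $\pi^a(\nu|_X)$ vanishes on sets
of dimension less than $D-2\epsilon$. As $\nu(X)\to1$ when $n^*\to\infty$, part (i) follows
by letting $\epsilon\to0$.

\emph{ad (ii):} If $k\ge1$ and $\chi_k(\nu)=\chi_{k+1}(\nu)$, then by \eqref{Delta} we may
replace $k$ by $k-1$. For $k=0$ the claim follows from
$\mu^a(B(\pi^ax,C\alpha_1(x|n)))\ge p_{x|n}$. So it suffices to consider $k\ge1$ and data
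with
\[
h_k>0,\qquad\epsilon<1/\chi_k-1/\chi_{k+1},\qquad\delta\le c_0b\,\epsilon,\quad
\text{where }b:=\min\{1,h_k\}.
\]
Put $n_0:=\lfloor n/\chi_{k+1}\rfloor$, $\ell:=\lfloor\epsilon n\rfloor$ and
$n_1:=n_0+\ell\le n/\chi_k\le L$. For active $w$ we have
\begin{equation}\label{Kw}
K(w)\gtrapprox\prod_{i\le k}e^{n-|w|\chi_i},\quad\text{with $\approx$ if }n_0\le|w|\le n_1 .
\end{equation}
If $c_0$ is small and $n$ is large, active words of length $n_1$ satisfy $j(w)\le k$. So
Lemma \ref{lem:fill} allows us to define
\[
\zeta':=\sum_{|w|=n_1,\ w\text{ active}}\zeta[w]\,\eta_w .
\]
Let $u$ be active with $|u|=n_0$, and let $|uv|\le L$. By \eqref{Kw},
\[
\zeta[uv]\lessapprox e^{-hn_0}e^{-h_k|v|}\,K(uv)/K(u).
\]
The measures $\zeta$ and $\zeta'$ agree on cylinders of length at most $n_1$. By
Lemma \ref{lem:fill}, $\zeta'[uv]$ therefore satisfies the same bound with
$\min\{|v|,\ell\}$ in place of $|v|$. Apply Lemma \ref{lem:cancel} to the restriction of
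$\zeta-\zeta'$ to $[u]$, with $B\approx e^{-hn_0}$, and sum over $u$. This gives
$\EE\|(\zeta-\zeta')^a_\rho\|_1\lessapprox ne^{-\theta b\epsilon n/2}$. If $c_0$ is small
enough, Borel--Cantelli shows that
\begin{equation}\label{close}
\|(\zeta-\zeta')^a_\rho\|_1\text{ decays exponentially in $n$, for almost every }a.
\end{equation}

Let $M_1$ be the essential supremum of $d\zeta'/d\PP$, and let $\rho^dM_2$ be the volume of
the support of $(\zeta')^a_\rho$. By Lemma \ref{lem:fill}, \eqref{cover} and \eqref{Kw},
\[
M_1\lessapprox e^{(H-h)n_1}\prod_{i\le k}e^{(\gamma_i-1)(n-n_1\chi_i)},\qquad
M_2\lessapprox e^{hn_1}\prod_{i\le k}e^{n-n_1\chi_i}.
\]
The product of the right sides is $\exp(n\sum_{i\le k}\gamma_i+n_1H_k)$. Hence
$M_1M_2\le\rho^{-\Delta_k-C_1\epsilon}$ for large $n$. Put
$\tau:=\rho^{\Delta_k+(C_1+1)\epsilon}$. Now let $B_n$ be the union of the cylinders of
length $2n$ which contain some $x\in Y_n$ with $\mu^a(B(\pi^ax,3\rho))\le\tau$, and let $Z$
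be the $\rho$-neighbourhood of $\pi^aB_n$. For $z\in Z$,
\[
(\zeta')^a_\rho(z)\le C\rho^{-d}M_1\,\mu^a(B(z,\rho))\le C\rho^{-d}M_1\tau .
\]
Consequently
\[
\mm(B_n)=\zeta(B_n)\le\int_Z\zeta^a_\rho\le\|(\zeta-\zeta')^a_\rho\|_1+CM_1M_2\tau
\le\|(\zeta-\zeta')^a_\rho\|_1+C\rho^\epsilon .
\]
By \eqref{close}, $(B_n)$ is negligible. For every ergodic $\nu$ close to the data, the
upper limit in (ii) is thus at most $\Delta_k+(C_1+1)\epsilon$ almost everywhere. Letting
$\epsilon\to0$ proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

The regularity of $T$ is in Lemma \ref{lem:T}(C). Fix $a$ as in
Proposition \ref{prop:loc} and write $\mu:=\mu^a$. By Lemma \ref{lem:upper}, at most
$C\rho^{-q\alpha-T(q)}$ cubes of side $\rho$ have mass at least $\rho^\alpha$. A point of
lower local dimension less than $\alpha$ is within distance $\rho$ of such a cube for
infinitely many dyadic $\rho$. Hence, for all $\alpha\ge0$,
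\begin{equation}\label{legendre}
\dim_H\Big\{z:\liminf_{\rho\to0}\frac{\log\mu(B(z,\rho))}{\log\rho}\le\alpha\Big\}\le
f(\alpha):=\min_{0\le q\le1}\big(q\alpha+T(q)\big).
\end{equation}

\emph{ad (c):} Choose $q\in[0,1]$ with $\alpha=-T'(q)$. Then
$f(\alpha)=q\alpha+T(q)=D(\nu_q)$. By Lemma \ref{lem:T}(C) and
Proposition \ref{prop:loc}(ii), the upper local dimension of $\mu$ is at most $\alpha$ at
$\pi^a\nu_q$-almost every point. If $\alpha'<\alpha$, then $f(\alpha')<f(\alpha)$. This is
clear for $q>0$, and for $q=0$ it follows from $\alpha'+T'(0)<0$. By \eqref{legendre} and
Proposition \ref{prop:loc}(i), the lower local dimension of $\mu$ is therefore at least
$\alpha$ at $\pi^a\nu_q$-almost every point. So $\pi^a\nu_q(E(\mu,\alpha))=1$. Using
Proposition \ref{prop:loc}(i) and \eqref{legendre} once more, we obtain
$\dim_HE(\mu,\alpha)=f(\alpha)$.

\emph{ad (a):} Let $\alpha:=-T'(q)$ and $\epsilon>0$. There are $\rho_0>0$ and a set $X$ of
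positive $\pi^a\nu_q$-measure such that $\mu(B(z,\rho))\ge\rho^{\alpha+\epsilon}$ for
$z\in X$ and $\rho<\rho_0$. The lower box dimension of $X$ is at least
$\dim_HX\ge f(\alpha)$. So for all small $\rho$ there are at least
$\rho^{-f(\alpha)+\epsilon}$ disjoint balls of radius $\rho$ centred in $X$. It follows that
$S_q(\mu,\rho)\ge C^{-1}\rho^{-T(q)+2\epsilon}$. The upper bound is Lemma \ref{lem:upper}.

\emph{ad (b):} Combine (a) with Lemma \ref{lem:quant}. \qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

\subsection{On arbitrary matrices}

The existence proof in \cite{KZ} concatenates approximate squares stage by stage. We
follow the same plan, but we need a substitute for \eqref{QM} to control the singular
values of concatenated words. The use of the Zariski topology to choose connecting words
follows \cite{BoMo}.

Let $G$ be the Zariski closure of $\{A_u\}$ in $GL_d(\mathbb C)$. It is a group. Its
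identity component $G^0$ is an irreducible variety and a normal subgroup of finite index,
and $\{A_u\}$ is Zariski dense in every coset. Let $\cA$ be the algebra spanned by $G^0$
acting on $\bigoplus_{k=0}^d\Lambda^k\mathbb C^d$. By Wedderburn's principal theorem,
$\cA=\bigoplus_i\mathcal S_i\oplus J$, where the radical $J$ is a nilpotent ideal and
$\bigoplus_i\mathcal S_i$ is a subalgebra which is a direct sum of full matrix algebras.
Let $\tau_i:\cA\to\mathcal S_i$ be the projection, which is a homomorphism. Let $1_i$ be
the unit of $\mathcal S_i$, so that $\sum_i1_i=1$, and let $\varepsilon_i\in\mathcal S_i$
be the first diagonal matrix unit. Let $\mathcal R$ be the finite family of
representations of $\cA$ consisting of the $\Lambda^k$ and the $\tau_i$. For
$\tau\in\mathcal R$ and $g_1,\dots,g_j\in G^0$ put
\[
\Theta_\tau(g_1,\dots,g_j):=\max\Big\{\prod_{l=1}^j\|\tau_{i_l}(g_l)\|:\
\tau(\varepsilon_{i_1}\cA\,\varepsilon_{i_2}\cdots\cA\,\varepsilon_{i_j})\ne0\Big\}.
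\]
We call the sequences $(i_1,\dots,i_j)$ occurring here \emph{admissible}.

\begin{lemma}\label{lem:alg}
Let $m\ge2$.
\begin{enumerate}[(A)]
\item If $j\le m$ and $\|g_l^{\pm1}\|\le B$ for all $l$, then
$\|\tau(g_1\cdots g_j)\|\le C_mB^C\Theta_\tau(g_1,\dots,g_j)$, where $C$ does not depend
on $m$.
\item Let $X_1,\dots,X_{m-1}$ be Zariski dense subsets of $G^0$. There are $\kappa>0$ and a
finite set $X\subset\prod_lX_l$ such that, for any $g_1,\dots,g_m\in G^0$, some
$(c_l)\in X$ satisfies
\[
\|\tau(g_1c_1g_2\cdots c_{j-1}g_j)\|\ge\kappa\,\Theta_\tau(g_1,\dots,g_j)\quad
\text{for all }\tau\in\mathcal R,\ j\le m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{ad (A):} Write $g_l=\sum_i\tau_i(g_l)+\sum_i1_in_l$ with $n_l\in J$, and expand the
product. Both summands with index $i$ lie in the ideal generated by $\varepsilon_i$. So a
term with non-zero image under $\tau$ has an admissible sequence of indices. It also has
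fewer than $\dim\cA$ factors from $J$. Since
$\|\tau_i(g_l)\|\ge\|\tau_i(g_l^{-1})\|^{-1}$, each such factor satisfies
$\|1_in_l\|\le CB^C\|\tau_i(g_l)\|$.

\emph{ad (B):} Fix $\tau$ and an admissible sequence. Choose $y_l\in J^{r_l}$, where
$J^0:=\cA$, such that $\tau(\varepsilon_{i_1}y_1\cdots\varepsilon_{i_j}y_j)\ne0$ and
$\sum_lr_l$ is maximal. Given $g_l$, let $\lambda_l$ be an entry of $\tau_{i_l}(g_l)$ of
largest modulus. There are matrix units $x_l,x_l'\in\mathcal S_{i_l}$ such that
$x_lg_lx_l'=\varepsilon_{i_l}(\lambda_l+n_l')$ with $n_l'\in J$. By maximality, all terms
containing some $n_l'$ vanish under $\tau$, so
\[
\tau(x_1g_1x_1'y_1\cdots x_jg_jx_j'y_j)=\lambda_1\cdots\lambda_j\,
\tau(\varepsilon_{i_1}y_1\cdots\varepsilon_{i_j}y_j).
\]
Thus, for each single pair $(\tau,j)$, the inequality in (B) holds with suitable $c_l$ from
a fixed bounded subset of $\cA$.

Regard the matrix entries of $\tau(g_1c_1\cdots c_{j-1}g_j)$ as functions of
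$(c_l)\in(G^0)^{m-1}$. They lie in a fixed finite-dimensional space of regular functions,
on which we fix a norm. Since $G^0$ spans $\cA$, multilinearity shows that one entry
$\varphi_{\tau,j}$ has norm at least $C_m^{-1}\Theta_\tau(g_1,\dots,g_j)$. The variety
$(G^0)^{m-1}$ is irreducible, so a product of non-zero regular functions is non-zero. By
compactness, $\prod_{\tau,j}\varphi_{\tau,j}/\|\varphi_{\tau,j}\|$ stays away from zero in
the finite-dimensional space spanned by such products. By Zariski density, the maximum
modulus over a suitable finite set $X\subset\prod_lX_l$ is a norm on that space. So the
product is bounded below in modulus at some point of $X$. All its factors are bounded
above on $X$, hence each is bounded below at that point.
\end{proof}

\begin{lemma}\label{lem:amp}
There is $C$ such that, for every $m\ge2$, all sufficiently small $\rho$, and all integers
$M\ge1$,
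\[
W_q(\rho^M)\ge\big(\rho^{C/m}\,W_q(\rho)\big)^M .
\]
\end{lemma}

\begin{proof}
Put $L:=\lceil m^{-1}\log_2(1/\rho)\rceil$. Constants $C$ do not depend on $m$. We take
$\rho$ so small that the constants $C_m$, which do, are at most $L$. Fix representatives
of the cosets of $G^0$, including the identity. The \emph{type} of a word $u$ of length $L$
consists of the coset of $A_u$ and the integer parts of $\log p_u$ and of all
$\log\|\tau_i(bA_ub'^{-1})\|$, where $b,b'$ are representatives with
$bA_ub'^{-1}\in G^0$. There are at most $L^C$ types.

Choose $\eta,t$ in the definition of $W_q(\rho)$ with
$\eta(\Sigma)t^{q-1}\ge W_q(\rho)/2$. There are type classes $E_1,\dots,E_m$ such that the
set $E$ of concatenations $u_1\cdots u_m$, $u_j\in E_j$, satisfies
$\eta(E)\ge L^{-Cm}\eta(\Sigma)\ge e^{-L}\eta(\Sigma)$. For $0\le j\le m$ put
$N_j:=\prod_{l\le j}\card E_l$, and let $K_j$ be the maximum of $K_\rho(u_1\cdots u_j)$ over
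$u_l\in E_l$. Then $K_m=1$, and
\begin{equation}\label{class}
\PP(E)\ge e^{-L}\eta(\Sigma),\qquad tN_jK_j\ge e^{-L}\eta(\Sigma).
\end{equation}

Choose representatives $b_0=\mathrm{Id},b_1,\dots,b_m$ with
$g_j(u):=b_{j-1}A_ub_j^{-1}\in G^0$ for $u\in E_j$. Take any array $(u_{j,l})$ with
$u_{j,l}\in E_j$, $1\le l\le M$. Apply Lemma \ref{lem:alg}(B) repeatedly, with two factors
and the dense set $\{b_jA_cb_{j-1}^{-1}\}_c\cap G^0$. This joins
$u_{j,1},\dots,u_{j,M}$, by connecting words from a fixed finite set, into a word $U_j$
with $g_j(U_j)\in G^0$ and
\[
\|\tau_i(g_j(U_j))\|\ge C^{-M}\prod_{l=1}^M\|\tau_i(g_j(u_{j,l}))\|\quad\text{for all }i .
\]
Then apply it once with $m$ factors and the sets $\{b_jA_cb_j^{-1}\}_c\cap G^0$, to join
$U_1,\dots,U_m$ into a word $U$. Let $U^{(j)}$ be the prefix of $U$ which ends with $U_j$;
$U^{(0)}$ is empty. For any $u_l\in E_l$, the definition of the types and
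Lemma \ref{lem:alg}(A) give
\[
\phi_k(U^{(j)})\ge\big(C_m^{-1}\Theta_{\Lambda^k}(g_1(u_1),\dots,g_j(u_j))\big)^M\ge
\big(e^{-CL}\phi_k(u_1\cdots u_j)\big)^M .
\]
Hence $K_{\rho^M}(U^{(j)})\ge(e^{-CL}K_j)^M$ for $0\le j\le m$.

At most $C_m^M$ sequences of connecting words occur. Keeping the most frequent one, we get
a set $\mathcal U$ of at least $(e^{-L}N_m)^M$ distinct words $U$ of equal length. Let
$\zeta$ be the average of $\PP(\,\cdot\mid[U])$ over $U\in\mathcal U$. As
$p_U\ge(e^{-L}\PP(E)/N_m)^M$, \eqref{class} gives $\zeta\le(e^{CL}/\eta(\Sigma))^M\,\PP$.

Let $\zeta[w]>0$, and let $j$ be maximal with $|w|\ge|U^{(j)}|$. Then
$\zeta[w]\le(e^L/N_j)^M$. Moreover $K_{\rho^M}(w)\ge(e^{-CL}K_j)^M$. This is trivial if
$j=m$, and otherwise $w$ extends some $U^{(j)}$ by at most $3LM$ letters. By \eqref{class},
\[
\zeta[w]\le\big(e^{CL}t/\eta(\Sigma)\big)^MK_{\rho^M}(w).
\]
So, for large $C$, the measure $(e^{-CL}\eta(\Sigma))^M\zeta$ and the number $t^M$ are
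allowed in the definition of $W_q(\rho^M)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The function $W_q$ is monotone in $\rho$ and at most $\rho^{-d(1-q)}$. By
Lemma \ref{lem:amp}, the upper and lower limits defining $T_*(q)$ differ by at most $C/m$
for every $m$. So $T_*$ exists. It is convex, hence continuous, on $(0,1)$. It is positive,
because $\eta=\PP$ is allowed with $t=\rho^{1/C}$.

For the upper bound fix any $a$. The cubes of mass at most $\rho^{d/q}$ contribute at most
$C$ to $S_q(\mu^a,\rho)$. Divide the other cubes into $O(\log(2/\rho))$ classes with masses
in intervals $(t/2,t]$. Let $\eta$ be the restriction of $\PP$ to the preimage of one
class. Then $\eta[u]\le CtK(u)$ by \eqref{cover}. The class contributes at most
$2\eta(\Sigma)t^{q-1}\le CW_q(\rho)$.

For the lower bound let $\rho=e^{-n}$, and choose $\eta,t$ with
$\eta(\Sigma)t^{q-1}\ge W_q(\rho)/2$. By \eqref{energy} and Borel--Cantelli, for almost
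every $a$ we have $S_2(\pi^a\eta,\rho)\le n^3t\,\eta(\Sigma)$ for large $n$. H\"older's
inequality gives
\[
S_q(\mu^a,\rho)\ge S_q(\pi^a\eta,\rho)\ge\eta(\Sigma)^{2-q}S_2(\pi^a\eta,\rho)^{q-1}\ge
n^{-3}W_q(\rho)/2 .
\]
Thus, almost surely, $\beta(\mu^a,q)=T_*(q)$ for all rational $q\in(0,1)$. Monotonicity in
$q$ extends this to all $q\in(0,1)$, and Lemma \ref{lem:quant} applies.
\end{proof}

\subsection{On individual systems}\label{sec:ind}

Here $\|A_i\|<1$. We fix $a$ and write $\pi:=\pi^a$ and $\mu:=\mu^a$. Call an ergodic
measure $\nu$ \emph{regular} if $\chi_1(\nu)<\dots<\chi_d(\nu)$ and $\dim_H\pi\nu=D(\nu)$.
In this subsection the constants in $\lessapprox$ may depend on $\nu$.

\begin{lemma}\label{lem:mult}
Assume \eqref{QM} and let $\nu$ be regular. In Lemma \ref{lem:ext} one can choose $V_0$
such that every cube of side $\rho$ meets $\lessapprox e^{h_k^+\ell}$ of the sets
$\pi[ucv]$, $v\in V$.
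\end{lemma}

\begin{proof}
Extend $\nu$ to the two-sided shift $\sigma$. For a word $w$ let $P_w$ be the orthogonal
projection onto the span of the first $k$ right singular vectors of $A_w$. By Oseledets'
theorem, $P_{x_{-n}\cdots x_{-1}}$ converges almost surely to a projection $P_x$. Let
$\bar h_k$ be the conditional entropy of $x_0$ given $(x_n)_{n<0}$ and $P_x\pi x$, and put
$\bar h_0:=h$. Feng's Ledrappier--Young formula \cite[Theorems 1.3 and 1.4]{Fe23} states
that $\dim_H\pi\nu=\sum_iy_i$, where $y_i:=(\bar h_{i-1}-\bar h_i)/\chi_i$ is the dimension
of a measure on a line. So $0\le y_i\le1$ and $\sum_iy_i\chi_i\le h$. Under these
constraints the maximum of $\sum_iy_i$ is $D(\nu)$. Since the exponents are distinct, it is
attained only by making $y_1,y_2,\dots$ successively as large as possible. Hence
$\bar h_k=h_k^+$.

By martingale convergence and the density of continuous functions in $L^1$, there are
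$m\ge1$ and probability vectors $g(\,\cdot\mid w,z)$ on the alphabet, indexed by words $w$
of length $m$, continuous in $z\in\R^d$ and bounded away from zero, such that
\[
\int-\log g(x_0\mid x_{-m}\cdots x_{-1},P_x\pi x)\,d\nu(x)<h_k^++\delta .
\]
Let $R:=\max|\pi|$. Define
\begin{gather*}
r_M(x):=1/M+R\sup_{n\ge M}\|P_{x_{-n}\cdots x_{-1}}-P_x\|,\\
\Upsilon_M(x):=\sup\{-\log g(x_0\mid x_{-m}\cdots x_{-1},z):|z-P_x\pi x|\le r_M(x)\}\ge0 .
\end{gather*}
By dominated convergence we can fix $M\ge m$ with $\int\Upsilon_M\,d\nu<h_k^++\delta$. We
may assume that $\ell$ is large in terms of $\delta$, since otherwise the claim is trivial.
Let $V_0$ consist of the words $x|\ell$ with
$\sum_{0\le n<\ell}\Upsilon_M(\sigma^nx)\le(h_k^++\delta)\ell$. By Birkhoff's theorem,
$\nu(V_0)\ge1/2$.

Fix a cube $Q$ and $z\in Q$. Put $\epsilon:=C_2\delta$, with $C_2$ large in terms of $\nu$,
and let $I$ be the set of integers in $[\epsilon\ell,(1-\epsilon)\ell]$. Generate a random
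word $v=v_0\cdots v_{\ell-1}$ letter by letter. For $n\notin I$ choose $v_n$ uniformly. For
$n\in I$ choose it according to
\[
g(\,\cdot\mid v_{n-m}\cdots v_{n-1},\,P_wf_w^{-1}z),\qquad w:=uc\,(v|n).
\]
It suffices to show that every $v\in V$ with $\pi[ucv]\cap Q\ne\emptyset$ has probability
$\gtrapprox e^{-h_k^+\ell}$. Write $v=x|\ell$ with $x$ as in the definition of $V_0$. The
bound follows once we know that
\begin{equation}\label{decode}
|P_wf_w^{-1}z-P_{\sigma^nx}\pi\sigma^nx|\le r_M(\sigma^nx)\quad\text{for }n\in I.
\end{equation}
Since $\|P_wA_w^{-1}\|=1/\alpha_k(w)$, we have
\[
|P_wf_w^{-1}z-P_w\pi\sigma^nx|\le\sqrt d\,\rho/\alpha_k(w)+2R\max_i\|A_i\|^{\epsilon\ell},
\]
and $\rho/\alpha_k(w)\le Ce^{(2\delta-\epsilon\chi_k)\ell}$ by Lemma \ref{lem:ext}. It
remains to compare $P_w$ with $P_{v|n}$ when $k<d$. The top right singular vector of
$\Lambda^kA_w$ is the image under $(\Lambda^kA_{v|n})^\top$ of a vector of length at most
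$\phi_k(u)/\phi_k(w)$. Its component orthogonal to the top right singular vector of
$\Lambda^kA_{v|n}$ therefore has length at most
\[
\frac{\phi_k(u)\phi_k(v|n)}{\phi_k(w)}\cdot\frac{\alpha_{k+1}(v|n)}{\alpha_k(v|n)}\le
e^{(2d+2)\delta\ell-(\chi_{k+1}-\chi_k)\epsilon\ell}.
\]
These two singular vectors represent the ranges of $P_w$ and $P_{v|n}$. If $C_2$ is large,
all three error terms tend to zero as $\ell\to\infty$. So
$|P_wf_w^{-1}z-P_{v|n}\pi\sigma^nx|\le1/M$ for large $\ell$, and \eqref{decode} follows.
\end{proof}

\begin{proposition}\label{prop:transfer}
Assume \eqref{QM}. Suppose that, for each $q$, the vector $(h,H,\chi_1,\dots,\chi_d)(\nu_q)$
is a limit of the corresponding vectors of regular measures. Then $\beta(\mu,q)=T(q)$ for
all $q\in[0,1]$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:upper}, monotonicity in $q$ and continuity of $T$, it suffices to prove
the lower bound for $0<q<1$. We show by induction on $k=j(u)$ that, for every
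$\epsilon>0$,
\[
S_q(f_u\mu,\rho)\ge C_\epsilon^{-1}\rho^\epsilon\,\Psi_q(u).
\]
This is trivial for $k=0$. For $k\ge1$, Lemma \ref{lem:T}(D) provides a regular $\nu$ with
\[
h-qH-\sum_{i\le k}s_i(q)\chi_i-(1-q)h_k^+\ge-\epsilon .
\]
Take $\ell,c,V$ from Lemmas \ref{lem:ext} and \ref{lem:mult}. We have
$f_u\mu\ge\sum_{v\in V}p_{cv}f_{ucv}\mu$, and $(\sum_{i\le M}z_i)^q\ge M^{q-1}\sum_iz_i^q$
for $z_i\ge0$. Hence
\begin{align*}
S_q(f_u\mu,\rho)&\gtrapprox e^{-(1-q)h_k^+\ell}\sum_{v\in V}p_{cv}^qS_q(f_{ucv}\mu,\rho)\\
&\gtrapprox\rho^\epsilon e^{(h-qH-(1-q)h_k^+)\ell}\prod_{i\le k}
\Big(\frac{\alpha_i(u)e^{-\chi_i\ell}}\rho\Big)^{s_i(q)}\ge
\rho^\epsilon e^{-\epsilon\ell}\,\Psi_q(u).
\end{align*}
Here $\ell\le\ell_0+1+C\log(1/\rho)$ with $C$ independent of $\nu$. Choosing first
$\epsilon$ and then $\delta$ small completes the induction. Finally, take $u$ empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
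We use the following facts about strongly irreducible and proximal random matrix products
\cite[Part A, Chapters III and IV]{BL}. The law of the direction of $\Lambda^kA_{x|L}\,z$
under $\PP$ converges, uniformly in $z\ne0$, to a measure which vanishes on hyperplanes.
Moreover, the Lyapunov exponents of every Bernoulli measure with positive weights are
distinct; this also applies to the iterates of the system.

Let $\delta>0$. By the first fact and compactness, there are $L$ and $\kappa\in(0,1)$ such
that
\begin{equation}\label{connect}
\PP\big\{x:|B\,\Lambda^kA_{x|L}\,z|<\kappa\|B\|\,|z|\big\}\le\delta
\end{equation}
for all $k$, all endomorphisms $B$ of $\Lambda^k\R^d$ and all $z\in\Lambda^k\R^d$. With
$\delta<1/d$ this yields \eqref{QM}.

Fix $q$. Let $\nu'$ be the Bernoulli measure on blocks $uc$, $|u|=n$, $|c|=L$, with weights
$\nu_q[u]\,p_c$. These weights are positive by \eqref{gibbs}. Let $\nu$ be the average of
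the first $n+L$ shifts of $\nu'$. It is ergodic, and its characteristics are those of
$\nu'$ divided by $n+L$. The measure $\pi\nu$ is a finite convex combination of affine
images of $\pi\nu'$, so $\nu$ is regular by hypothesis. As $n\to\infty$ we have
$h(\nu)\to h(\nu_q)$ and $H(\nu)\to H(\nu_q)$. Put
$\Lambda_n:=\sum_{|u|=n}\nu_q[u]\log\phi_k(u)$. By \eqref{connect}, for every unit vector
$z$,
\[
\Lambda_n+\log\kappa-C\delta(n+L)\le\sum_{u,c}\nu_q[u]\,p_c\log|\Lambda^kA_{uc}\,z|\le
\Lambda_n .
\]
Since the blocks are independent, $-(n+L)(\chi_1+\dots+\chi_k)(\nu)$ satisfies the same
bounds. Letting $n\to\infty$ and then $\delta\to0$, we verify the hypothesis of
Proposition \ref{prop:transfer}. Lemma \ref{lem:quant} completes the proof.
\end{proof}

\subsection{Concluding remarks and examples}

When all the matrices are equal and diagonal, the recursion can be solved.

\begin{example}\label{ex}
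Let $A_i=\operatorname{diag}(e^{-\chi_1},\dots,e^{-\chi_d})$ for all $i$, where
$\log2<\chi_1<\dots<\chi_d$, as in \cite[Example 1.4]{BF13}. Put $R(q):=\log\sum_ip_i^q$,
$X_k:=\chi_1+\dots+\chi_k$, and
\[
R_k(q):=\min_{q\le q'\le1}\Big(\Big(1-\frac q{q'}\Big)X_k+\frac q{q'}R(q')\Big),\qquad
0<q\le1,
\]
so that $R_0=0$. Then
\begin{equation}\label{closed}
T(q)=\sum_{k=1}^d\frac{R_k(q)-R_{k-1}(q)}{\chi_k}.
\end{equation}
Indeed, \eqref{tk} and \eqref{gamma} show that $k\le k_*$ if and only if $X_k<\log N$, and
that then $\sum_{i\le k}\gamma_i\chi_i$ is the maximum of $(X_k-R(q))/q$ on $(0,q_{k-1}]$.
The derivative of this quotient has the sign of $R-qR'-X_k$, and $R-qR'$ is non-increasing
with value $\log N$ at $0$. So $q_k$ is its smallest maximizer on $(0,1]$. It follows that
$R_k(q)=\sum_{i\le k}(1-q\gamma_i)\chi_i$ for $q\le q_k$ and $R_k(q)=R(q)$ for $q\ge q_k$,
which gives \eqref{closed}.
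\end{example}

\begin{example}
Take the matrices of a Bedford--McMullen carpet, with $\chi_1=\log m$, $\chi_2=\log n$,
$3\le m<n$ and $N\le mn$. Put $\theta:=\log m/\log n$. Then $R_2=R$, and \eqref{closed}
becomes
\[
T(q)\log m=\theta R(q)+(1-\theta)R_1(q).
\]
The formula of \cite{KZ} for translations on the grid has the same shape, with $R_1(q)$
replaced by the logarithm of the sum of the $q$th powers of the row masses. Falconer's
expression is obtained by allowing only $q'\in\{q,1\}$ in the definition of $R_1$. If
$-\sum_ip_i\log p_i<\log m<\log N$, then $0<q_1<1$, and for $0<q<q_1$ the minimum is
attained only at $q'=q_1$. In this case Falconer's expression gives too large a value of
$D_r(\mu^a)$ for all large $r$ and almost every $a$.
\end{example}

Our results concern exponents only. We do not know when the quantization coefficients of a
typical $\mu^a$ are positive and finite, as they are on carpets \cite{KZ,Zh}. We have not
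proved part (c) of Theorem \ref{thm1} in the settings of Theorems \ref{thm2} and
\ref{thm3}, and we make no claim about $q\notin[0,1]$.

\begin{thebibliography}{99}

\bibitem{BaMo} B. B\'ar\'any and R. Mohammadpour, Hausdorff spectrum of Lyapunov exponents
for higher-dimensional self-affine systems, arXiv:2609.19309.

\bibitem{BF13} J. Barral and D.-J. Feng, Multifractal formalism for almost all self-affine
measures, Comm. Math. Phys. 318 (2013), 473--504; arXiv:1110.6578.

\bibitem{BF21} J. Barral and D.-J. Feng, On multifractal formalism for self-similar measures
with overlaps, Math. Z. 298 (2021), 359--383.

\bibitem{BKK} A. Batsis, A. K\"aenm\"aki and T. Kempton, Local dimension spectrum for
dominated planar self-affine sets, arXiv:2401.13626.

\bibitem{BoMo} J. Bochi and I. D. Morris, Equilibrium states of generalised singular value
potentials and applications to affine iterated function systems, Geom. Funct. Anal. 28
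(2018), 995--1028.

\bibitem{BV} C. Bonatti and M. Viana, Lyapunov exponents with multiplicity 1 for
deterministic products of matrices, Ergodic Theory Dynam. Systems 24 (2004), 1295--1330.

\bibitem{BL} P. Bougerol and J. Lacroix, Products of random matrices with applications to
Schr\"odinger operators, Birkh\"auser, 1985.

\bibitem{CFH} Y.-L. Cao, D.-J. Feng and W. Huang, The thermodynamic formalism for
sub-additive potentials, Discrete Contin. Dyn. Syst. 20 (2008), 639--657.

\bibitem{Fa88} K. J. Falconer, The Hausdorff dimension of self-affine fractals, Math. Proc.
Cambridge Philos. Soc. 103 (1988), 339--350.

\bibitem{Fa99} K. J. Falconer, Generalized dimensions of measures on self-affine sets,
Nonlinearity 12 (1999), 877--891.

\bibitem{Fe11} D.-J. Feng, Equilibrium states for factor maps between subshifts, Adv. Math.
226 (2011), 2470--2502.

\bibitem{Fe23} D.-J. Feng, Dimension of invariant measures for affine iterated function
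systems, Duke Math. J. 172 (2023), 701--774; arXiv:1901.01691.

\bibitem{FF} D.-J. Feng and Z. Feng, Typical self-affine sets with non-empty interior,
Asian J. Math. 27 (2023).

\bibitem{FW} D.-J. Feng and Y. Wang, A class of self-affine sets and self-affine measures,
J. Fourier Anal. Appl. 11 (2005), 107--124.

\bibitem{Fr} J. M. Fraser, On the $L^q$-spectrum of planar self-affine measures, Trans.
Amer. Math. Soc. 368 (2016), 5579--5620.

\bibitem{GL} S. Graf and H. Luschgy, Foundations of quantization for probability
distributions, Lecture Notes in Math. 1730, Springer, 2000.

\bibitem{HR} M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine sets and
measures with overlaps, J. Eur. Math. Soc. 24 (2022), 2361--2441.

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon, Hausdorff dimension for randomly
perturbed self affine attractors, Comm. Math. Phys. 270 (2007), 519--544.

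\bibitem{KNZ} M. Kesseb\"ohmer, A. Niemann and S. Zhu, Quantization dimensions of compactly
supported probability measures via R\'enyi dimensions, Trans. Amer. Math. Soc. 376 (2023),
4661--4678.

\bibitem{KZ} M. Kesseb\"ohmer and S. Zhu, On the quantization for self-affine measures on
Bedford--McMullen carpets, Math. Z. 283 (2016), 39--58.

\bibitem{Ko} I. Kolossv\'ary, The $L^q$ spectrum of self-affine measures on sponges,
J. Lond. Math. Soc. 108 (2023), 666--701.

\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, Dimension of affine iterated function systems on
$\R^d$, arXiv:2610.15485.

\bibitem{LM} L. J. Lindsay and R. D. Mauldin, Quantization dimension for conformal iterated
function systems, Nonlinearity 15 (2002), 189--199.

\bibitem{Ra} A. Rapaport, On self-affine measures associated to strongly irreducible and
proximal systems, Adv. Math. 449 (2024), 109734.

\bibitem{Ry} B. Ya. Ryabko, Twice-universal coding, Problems Inform. Transmission 20
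(1984), 173--177.

\bibitem{So} B. Solomyak, Measure and dimension for some fractal families, Math. Proc.
Cambridge Philos. Soc. 124 (1998), 531--546.

\bibitem{Zh} S. Zhu, Asymptotic order of the quantization errors for a class of self-affine
measures, Proc. Amer. Math. Soc. 146 (2018), 637--651.

\bibitem{Box} Self-affine sets with distinct lower and upper box dimensions, preprint,
arXiv:2612.11237.

\end{thebibliography}

\end{document}
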